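\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\bf Asymptotics at singular points of the unstable\\ obstacle problem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the free boundary points at which a solution of $-\Delta u=\chi_{\{u>0\}}$ has zero gradient and grows faster than quadratically. Andersson, Shahgholian and Weiss classified them in dimensions two and three. We classify them in every dimension: the blow-up is unique, and in suitable coordinates it is an explicit multiple of $|x'|^2/k-|x''|^2/l$, with $x'\in\R^k$ and $x''\in\R^l$. We obtain a rate of convergence, optimal for $k+l\ge3$, and show that the points of each type lie on $C^1$ manifolds. All types occur, and those with $k+l\ge3$ occur for energy minimizers. In the parabolic problem the only additional profiles are shrinking spheres and cylinders.

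The free boundary is absent from the linearized problem, so it can be handled as a perturbation of the heat semigroup. This leads to a gradient system for a symmetric matrix, whose equilibria and decay exponents we compute through a steepest descent formula.
\end{abstract}

2020 {\bf MSC:} 35R35, 35B44, 35J61, 35K58

\section{Introduction}

Consider a solid that releases heat wherever its temperature is above an ignition threshold. If $u$ is the temperature measured from that threshold, the simplest model is
\begin{equation}\label{par}
u_t-\Delta u=f\,\chi_{\{u>0\}}+g,
\end{equation}
where $f>0$ is the rate of heat release and $g$ is an external source. Steady states solve
\begin{equation}\label{ell}
-\Delta u=f\,\chi_{\{u>0\}}+g.
\end{equation}
The free boundary $\partial\{u>0\}$ is the edge of the burning region. For $f=1$, $g=0$, equation \eqref{ell} is the obstacle problem with the sign reversed, and it is called the \emph{unstable obstacle problem}. With variable $f$ and $g$ it includes the equation of optimal composite membranes \cite{CGIKO}.

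The right-hand side is bounded, so $\nabla u$ is continuous, and the zero set is a $C^1$ surface wherever $\nabla u\ne0$. At a point where $u$ and $\nabla u$ both vanish, the second derivatives may be unbounded. Which shapes can the free boundary take at such a point, and does it settle on a single shape as we zoom in?

Monneau and Weiss \cite{MW} showed for the model case that, at these points, subsequences of normalized rescalings converge to harmonic quadratic polynomials. They also proved that in the plane the free boundary of an energy minimizer is analytic; see \cite{CKT} for composite membranes. Andersson and Weiss \cite{AW} constructed a planar solution with a cross-shaped singularity. Andersson, Shahgholian and Weiss proved uniqueness of the blow-up in the plane \cite{ASW1} and gave a complete description in $\R^3$ \cite{ASW2}. There, up to rotations and positive factors, only $x_1x_2$ and $\pm(\frac12(x_1^2+x_2^2)-x_3^2)$ occur, and stable singularities exist. In higher dimensions they treated the points with a cross-shaped blow-up \cite{ASW3}. To our knowledge, for $n\ge4$ it has remained open which polynomials occur, and whether the blow-up is unique at the other points. We answer both questions, for \eqref{ell} and for \eqref{par}.

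Our plan has a parallel in the work of Gonz\'alez and Gualdani \cite{GG} on the Lasry--Lions model of price formation. They observed that the free boundary drops out of the linearized operator and returns only as a lower order term. The asymptotics are then decided on the finite dimensional kernel of that operator, near a manifold of equilibria. Here the role of time is played by $|\log r|$, where $r$ is the scale. The kernel consists of the quadratic caloric polynomials, and the free boundary contributes a bounded force, which is small compared with the solution.

For \eqref{ell}, the idea of following the quadratic part of $u$ from scale to scale is due to \cite{ASW1,ASW2}. Section~\ref{s:semi} and Lemma~\ref{l:force} are a continuous, parabolic form of their reduction. The main new step is the solution of the reduced system in all dimensions. We write its vector field as an integral along a path of steepest descent, a classical device for Gaussian quadratic forms (see \cite{Rice}). The inequalities that we need then hold at each point of the path.

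\section{Main results}

Let $\cQ_r=B_r\times(-r^2,0]\subset\R^n\times\R$. Throughout, $u$ is a bounded solution of \eqref{par} in $\cQ_1$, locally in $W^{2,1}_q$ for all $q<\infty$. The functions $f,g$ are H\"older continuous of exponent $\alpha\in(0,1]$ in the parabolic distance, and $\inf f>0$. In the \emph{stationary case}, $n\ge2$ and $u,f,g$ do not depend on $t$. By translation and scaling it suffices to study the sets
\begin{align*}
Z&=\{x_0\in B_{1/2}: u(x_0,0)=0,\ \nabla u(x_0,0)=0\},\\
\Sigma&=\Big\{x_0\in Z:\ \limsup_{r\to0}\ r^{-2}\sup_{\cQ_r}|u(x_0+\cdot,\cdot)|=\infty\Big\}.
\end{align*}

To a symmetric matrix $P$ we associate the caloric polynomial
$$q_P(x,t)=x\cdot Px+2t\tr P.$$
For integers $k,l\ge0$ with $1\le k+l\le n$, let $\cA_{k,l}$ be the set of symmetric matrices with $k$ eigenvalues $1/k$, $l$ eigenvalues $-1/l$, and all other eigenvalues zero. For $A\in\cA_{k,l}$, in suitable coordinates with $x'\in\R^k$ and $x''\in\R^l$, the polynomial $q_A$ is
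$$\frac{|x'|^2}k-\frac{|x''|^2}l\quad(k,l\ge1),\qquad
\frac{|x'|^2}k+2t\quad(l=0),\qquad -\frac{|x''|^2}l-2t\quad(k=0).$$
For $k,l\ge1$ we set, with $\mathrm B$ the Beta function,
\begin{equation}\label{ckl}
c_{k,l}=\frac{k^{k/2}\,l^{l/2}}{(k+l)^{(k+l)/2}\,\mathrm B(\frac k2,\frac l2)},\qquad
c_{k,0}=c_{0,k}=\frac{(k/2)^{k/2}e^{-k/2}}{\Gamma(k/2)}.
\end{equation}

\begin{thm}\label{t:par}
For every $x_0\in\Sigma$ there are $k,l$ and $A\in\cA_{k,l}$ such that, as $r\to0$,
$$\frac{u(x_0+rx,r^2t)}{r^2|\log r|}\longrightarrow c_{k,l}\,f(x_0,0)\,q_A(x,t)$$
uniformly in $\cQ_1$, together with the spatial gradient.
\end{thm}

We call $(k,l)$ the \emph{type} of $x_0$, and write $\Sigma_{k,l}$ for the set of points of that type.

\begin{thm}\label{t:ell}
In the stationary case every type has $k,l\ge1$. Let $x_*\in\Sigma_{k,l}$ and
$$\beta=\frac2{2+\max\{k,l\}}.$$
There are a neighborhood $\mathcal U$ of $x_*$ and constants $C,r_0>0$ with the following properties.
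\begin{enumerate}
\item For $x_0\in\Sigma_{k,l}\cap\mathcal U$, with matrix $A_{x_0}$, and for $r\le r_0$,
\begin{equation}\label{rate}
\Big\|\frac{u(x_0+rx)}{r^2|\log r|}-c_{k,l}f(x_0)\,x\cdot A_{x_0}x\Big\|_{C^1(B_1)}\le C|\log r|^{-\beta}.
\end{equation}
\item Every point of $Z\cap\mathcal U$ belongs to $\Sigma_{k',l'}$ for some $k'\ge k$, $l'\ge l$.
\item The set $\Sigma_{k,l}\cap\mathcal U$ lies in a $C^1$ manifold of dimension $n-k-l$ whose tangent spaces have modulus of continuity $C|\log r|^{-\beta}$. If $k+l=n$, then $x_*$ is isolated in $Z$.
\end{enumerate}
\end{thm}

The next result shows that these statements are sharp.

\begin{thm}\label{t:ex}
Let $f=1$ and $g=0$.
\begin{enumerate}
\item Every type occurs. If $k,l\ge1$, it occurs for a stationary solution.
\item If $k,l\ge1$ and $k+l\ge3$, there is a stationary solution with $0\in\Sigma_{k,l}$ for which the left side of \eqref{rate} at $x_0=0$ is at least $c|\log r|^{-\beta}$ for small $r$, with $c>0$.
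\item If $k,l\ge1$ and $k+l\ge3$, there is a stationary solution with $\Sigma=\Sigma_{k,l}=B_{1/2}\cap(\{0\}\times\R^{n-k-l})$ that is the unique minimizer of
$$\mathcal E(v)=\int_{B_1}\big(|\nabla v|^2-2v_+\big)$$
for its boundary values.
\end{enumerate}
\end{thm}

In particular, for every $n\ge3$ a minimizer can have a singular set of dimension $n-3$.

We now describe the reduced system. Let $\xi$ be a standard Gaussian vector in $\R^n$. Matrices carry the Frobenius inner product and norm. For symmetric $P\ne0$ put
\begin{equation}\label{V}
\begin{gathered}
Q_P=\xi\cdot P\xi-\tr P,\qquad N(P)=\tfrac12\E\,(Q_P)_+,\\
V(P)=\tfrac12\E\big[(\xi\otimes\xi-I)\chi_{\{Q_P>0\}}\big].
\end{gathered}
\end{equation}
We will show that the quadratic part of $u$ at scale $e^{-s}$ solves $P'=f(x_0,0)V(P)$ up to a small error.

The paper is arranged as follows. Section~\ref{s:stat} finds the stationary directions of $V$, and Section~\ref{s:lin} studies their stability. Section~\ref{s:semi} splits $u$ by means of the heat semigroup. Section~\ref{s:non} estimates the free boundary term and proves the theorems. An elementary probability bound is left to the Appendix.

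\section{The stationary states}\label{s:stat}

Since $Q_P$ has no atoms, $V$ is continuous and odd on $\{P\ne0\}$. It is homogeneous of degree zero, and
$$V=\nabla N,\qquad \langle V(P),P\rangle=N(P)\ge c|P|.$$
If $\tr P=0$, the event $\{Q_P>0\}$ is independent of $|\xi|$, and so $\tr V(P)=0$.

Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $P$. By reflection symmetry, $V(P)$ is diagonal in an eigenbasis of $P$, with entries $v_j=\frac12\E[(\xi_j^2-1)\chi_{\{Q_P>0\}}]$. For $z$ in the upper half-plane define, with principal branches,
$$\Phi(z)=-\frac12\sum_j\big(\log(1-\lambda_jz)+\lambda_jz\big),\qquad M=e^\Phi.$$
On the imaginary axis we have
$$\E\,e^{zQ_P/2}=M(z),\qquad \E\big[(\xi_j^2-1)e^{zQ_P/2}\big]=\frac{\lambda_jz\,M(z)}{1-\lambda_jz}.$$
A finite signed measure $\nu$ with zero mass and no atoms satisfies the inversion formula $\nu((0,\infty))=\frac1\pi\int_0^\infty\im\hat\nu(y)\,dy/y$, where $\hat\nu(y)=\int e^{iy\tau}d\nu(\tau)$. Hence $v_j=0$ if $\lambda_j=0$, and otherwise
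\begin{equation}\label{G}
v_j=\lambda_jG(\lambda_j),\qquad G(\lambda):=\frac1{2\pi}\im\int_0^{i\infty}\frac{M(z)}{1-\lambda z}\,dz\quad(\lambda\ne0).
\end{equation}
The function $G$ depends on $P$. Note that $V(P)$ is a scalar on each eigenspace of $P$.

For $z=x+iy$ with $y>0$, set
$$\theta(\lambda,z)=-\arg(1-\lambda z),\qquad
\vartheta(\lambda,z)=\frac{\theta(\lambda,z)}\lambda=\int_0^1\frac{y\,d\tau}{|1-\tau\lambda z|^2}.$$
The last expression is smooth in $\lambda$, and $\vartheta(0,z)=y$.

\begin{lemma}\label{l:path}
There are $Y\in(0,\infty]$ and a smooth curve $z(y)=x(y)+iy$, $0<y<Y$, on which
\begin{equation}\label{constraint}
\sum_j\lambda_j\big(\vartheta(\lambda_j,z)-y\big)=0.
\end{equation}
The measure $d\mu=-dM(z(y))$ is a probability measure on $(0,Y)$ with positive density, and
\begin{equation}\label{rep}
G(\lambda)=\frac1{2\pi}\int_0^Y\vartheta(\lambda,z(y))\,d\mu(y)\qquad(\lambda\ne0).
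\end{equation}
Moreover, $Y=\infty$ if and only if $\tr P=0$.
\end{lemma}

\begin{proof}
Using the symmetry $(P,\lambda,z)\mapsto(-P,-\lambda,-\bar z)$, we may assume $\tr P\ge0$. Let $P$ have $k\ge1$ positive and $l$ negative eigenvalues. The left side of \eqref{constraint} equals $2\im\Phi(z)$, and
$$\partial_x\im\Phi=\im\Phi'=\frac12\sum_j\frac{\lambda_j^2\,y}{|1-\lambda_jz|^2}>0.$$
As $x$ runs over $\R$, the function $2\im\Phi$ increases from $-\pi l-y\tr P<0$ to $\pi k-y\tr P$. So it has a unique zero $x(y)$ exactly when $y<Y:=\pi k/\tr P$, and $x(y)$ is smooth.

For small real $x$, the derivative $\Phi'(x)=\frac x2\sum\lambda_j^2/(1-\lambda_jx)$ has the sign of $x$. Therefore $x(y)\to0$ as $y\to0$. If $Y<\infty$, then $\im\Phi(x+iY)<0$ for every $x$, and so $x(y)\to+\infty$ as $y\to Y$. On the curve $\Phi$ is real, and
$$\frac d{dy}\Phi(z(y))=-\frac{|\Phi'|^2}{\im\Phi'}<0.$$
For large $|z|$ we have $|M(z)|\le C|z|^{-1/2}$. This holds in the whole upper half-plane if $\tr P=0$, and in its right half if $\tr P>0$. Thus $M$ decreases from $1$ to $0$ along the curve.

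The same bound lets us move the path in \eqref{G} onto the curve, closing it with large circular arcs. Since $M$ is real there and $\im\frac{\lambda\,dz}{1-\lambda z}=d\theta$, we obtain
$$2\pi\lambda G(\lambda)=\int M\,d\theta=\int\theta\,d\mu.$$
The boundary terms vanish because $\theta$ is bounded and tends to zero at $z=0$.
\end{proof}

\begin{lemma}\label{l:point}
Suppose $\lambda_1>0$, let $z$ satisfy \eqref{constraint}, and write $\vartheta=\vartheta(\cdot,z)$. Then
$$\vartheta'(\lambda_1)<0,\qquad \vartheta(\lambda)>\vartheta(\lambda_1)\quad\text{for }0<\lambda<\lambda_1.$$
If $P$ has a negative eigenvalue, then also $\vartheta(0)>\vartheta(\lambda_1)$.
\end{lemma}

\begin{proof}
The value $\vartheta(\lambda)$ is the mean, between $0$ and $\lambda$, of
$$\omega(\tau)=\frac{y}{1-2\tau x+\tau^2|z|^2}.$$
This function increases for $\tau<x/|z|^2$ and decreases afterwards. We also have
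$$\lambda^2\vartheta'(\lambda)=\int_0^\lambda\tau\,\omega'(\tau)\,d\tau.$$
If $x\le0$, then $\vartheta'<0$ on $(0,\infty)$ and all claims follow.

Let $x>0$. There is $\bar\lambda\in(0,\infty]$ such that $\vartheta'>0$ on $(0,\bar\lambda)$ and $\vartheta'<0$ on $(\bar\lambda,\infty)$. On the negative axis $\vartheta<y$, so every negative eigenvalue gives a positive term in \eqref{constraint}. Hence some $\lambda_j>0$ satisfies $\vartheta(\lambda_j)\le y=\vartheta(0)$, strictly if there is a negative eigenvalue. This forces $\bar\lambda<\lambda_j\le\lambda_1$ and $\vartheta(\lambda_1)\le\vartheta(\lambda_j)$, which gives the claims.
\end{proof}

\begin{prop}\label{p:eq}
The matrix $V(P)$ is parallel to $P$ if and only if $P$ is a positive multiple of some $A\in\cA_{k,l}$. For such $A$ we have $V(A)=c_{k,l}A$.
\end{prop}

\begin{proof}
Let $V(P)=aP$. Then $G(\lambda_j)=a$ for every nonzero eigenvalue. By \eqref{rep} and Lemma~\ref{l:point}, all positive eigenvalues coincide. Since $V$ is odd, so do all negative ones.

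Suppose that both signs are present and $\tr P\ne0$. Then $Y<\infty$, so $G_0=\frac1{2\pi}\int y\,d\mu$ is finite. Integrating \eqref{constraint} gives $(a-G_0)\tr P=0$. But $a=G(\lambda_1)<G_0$ by Lemma~\ref{l:point}, a contradiction. Hence either only one sign is present or $\tr P=0$. In both cases $P$ has the stated form.

Conversely, let $A\in\cA_{k,l}$ with $k\ge1$. The matrix $V(A)$ is scalar on each eigenspace, vanishes on $\ker A$, and is trace-free if $l\ge1$. So $V(A)=cA$ with
$$c=\tfrac12\E\big[(|\xi'|^2-k)\chi_{\{Q_A>0\}}\big].$$
If $l=0$, this is $\frac12\E(|\xi'|^2-k)_+=c_{k,0}$. If $l\ge1$, the variable $X=|\xi'|^2/(|\xi'|^2+|\xi''|^2)$ has the Beta$(\frac k2,\frac l2)$ law and is independent of the denominator. Thus $c=\frac12\E((k+l)X-k)_+$. This equals $c_{k,l}$, because
$$\frac d{dX}\big(X^{k/2}(1-X)^{l/2}\big)=-\tfrac12\big((k+l)X-k\big)X^{k/2-1}(1-X)^{l/2-1}.$$
The case $k=0$ follows by oddness.
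\end{proof}

\section{Linear stability}\label{s:lin}

In this section $\tr P=0$, so that $\lambda_1$ and $-\lambda_n$ are both comparable to $|P|$. Formally, the derivative of $V$ is an integral against the measure $\delta(Q_P)$, which is carried by the limiting free boundary. We need only its effect on the differences between eigenvalues of the same sign, and we read this off from \eqref{G}.

For $\lambda_j>0$ define
\begin{equation}\label{b}
\begin{gathered}
b_j(P)=\frac{|P|^2\lambda_1}{N(P)}\,D_j,\\
D_j=\frac{G(\lambda_j)-G(\lambda_1)}{\lambda_1-\lambda_j}
=-\frac1{2\pi}\im\int_0^{i\infty}\frac{zM(z)\,dz}{(1-\lambda_1z)(1-\lambda_jz)}.
\end{gathered}
\end{equation}
The integral defines $D_j$ also when $\lambda_j=\lambda_1$. The quantity $b_j$ is homogeneous of degree zero.

\begin{prop}\label{p:gap}
\begin{enumerate}
\item There is $b_0=b_0(n)>0$ such that $b_j\ge b_0$.
\item Let $2\le j\le k$. On the set where $|P|=1$ and $\lambda_k\ge\lambda_1/2$, the quantity $b_j$ is a Lipschitz function of the eigenvalues. On the positive multiples of $\cA_{k,l}$ it equals $2/(k+2)$.
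\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $|P|=1$ and $0\le\lambda\le\lambda_1$. By Lemma~\ref{l:point}, the quotient
$$\frac{\vartheta(\lambda,z(y))-\vartheta(\lambda_1,z(y))}{\lambda_1-\lambda},$$
extended by continuity to $\lambda=\lambda_1$, is positive. The point $z(y)$ depends continuously on $(P,y)$. By compactness the quotient is bounded below for $1\le y\le2$, uniformly in $P$ and $\lambda$. So is $\mu([1,2])=M(z(1))-M(z(2))$. Now apply \eqref{rep}, and pass to the limit if $\lambda_j=\lambda_1$.

(2) Work on the convex set of bounded trace-free vectors with $\lambda_1,\dots,\lambda_k\ge c$ and $\lambda_n\le-c$. There $|M(z)|\le C(1+|z|)^{-3/2}$ on the imaginary axis, and the integrand in \eqref{b} is $O((1+|z|)^{-5/2})$. Differentiating in an eigenvalue costs a factor $O(|z|)$, so $D_j$ is Lipschitz. The function $N$ is Lipschitz as well.

At $A\in\cA_{k,l}$ we have $N(A)=|A|^2G(1/k)$, and hence $b_j=-G'(1/k)/(kG(1/k))$. Put
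$$I_a=\im\int_0^{i\infty}(1-z/k)^{-a}(1+z/l)^{-l/2}\,dz,\qquad a=\tfrac k2+1.$$
Then $2\pi G(1/k)=I_a$ and $2\pi G'(1/k)/k=I_{a+1}-I_a$. Integrate the derivative of $(1-z/k)^{-a}(1+z/l)^{1-l/2}$ and take imaginary parts. This gives
$$a\Big(\frac1k+\frac1l\Big)I_{a+1}=\frac{a+l/2-1}{l}\,I_a,$$
that is, $I_{a+1}=\frac k{k+2}I_a$. Therefore $b_j=2/(k+2)$.
\end{proof}

Since $V$ is odd, the same statements hold for the negative eigenvalues, with $k$ and $l$ exchanged.

\section{Semigroup theory}\label{s:semi}

Let $h=u_t-\Delta u$. Fix a smooth cutoff $\zeta$, radial in $x$, that equals one on $B_{3/4}\times[-\frac12,0]$, does not depend on $t$ for $t\ge-\frac12$, and vanishes near the parabolic boundary of $\cQ_1$. Extend $\tilde u=\zeta u$ by zero. By interior gradient estimates, $\tilde h=\tilde u_t-\Delta\tilde u$ is bounded by $\Lambda:=C(\|u\|_\infty+\|h\|_\infty)$. For $x_0\in Z$ and $r=e^{-s}$, $s\ge2$, set
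$$U_r(x,t)=r^{-2}\tilde u(x_0+rx,r^2t).$$

In the variable $s$, the function $U_r(\cdot,-1)$ evolves under the operator $2(\Delta-\frac12x\cdot\nabla+1)$, plus a bounded force. The operator does not involve the free boundary. Its eigenvalues in Gaussian $L^2$ are $2-j$, $j\ge0$, and its kernel consists of the polynomials $q_P(\cdot,-1)$. The projection of $U_r(\cdot,-1)$ on the kernel is given by the matrix
$$P(s)=\tfrac12D^2\big(e^{r^2\Delta}\tilde u(\cdot,-r^2)\big)(x_0),$$
which depends continuously on $x_0$. The next lemma says that the other modes stay bounded.

\begin{lemma}\label{l:split}
The matrix $P(s)$ is Lipschitz, $|P(s)|\le C\Lambda s$, and for a.e.\ $s$
\begin{equation}\label{exact}
P'(s)=\tfrac12\E\big[(\xi\otimes\xi-I)\,\tilde h(x_0+\sqrt2\,r\xi,-r^2)\big].
\end{equation}
On $\R^n\times[-1,0]$,
\begin{equation}\label{rem}
|U_r-q_{P(s)}|+|\nabla(U_r-q_{P(s)})|\le C\Lambda(1+|x|^3).
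\end{equation}
In the stationary case $|\tr P(s)|\le C\Lambda$.
\end{lemma}

\begin{proof}
By Duhamel's formula, for $t>-r^2$,
$$H_r(\cdot,t):=e^{(t+r^2)\Delta}\tilde u(\cdot,-r^2)=\int_{-1}^{-r^2}e^{(t-\tau)\Delta}\tilde h(\cdot,\tau)\,d\tau,$$
and $P(s)=\frac12D^2H_r(x_0,0)$. Since
$$D^2e^{\tau\Delta}\varphi(x_0)=\frac1{2\tau}\E\big[(\xi\otimes\xi-I)\varphi(x_0+\sqrt{2\tau}\,\xi)\big],$$
we obtain \eqref{exact} and the bound on $P$.

For $-r^2\le t\le0$, the estimates $\|D^je^{\tau\Delta}\varphi\|_\infty\le C\tau^{-j/2}\|\varphi\|_\infty$ give
$$|\tilde u-H_{2r}|+r|\nabla(\tilde u-H_{2r})|\le C\Lambda r^2,\qquad
|D^jH_{2r}|\le C\Lambda r^{2-j}\quad(j=3,4).$$
As $x_0\in Z$, we have $|H_{2r}|+r|\nabla H_{2r}|\le C\Lambda r^2$ at $(x_0,0)$. Taylor's formula for the caloric function $H_{2r}$ now gives \eqref{rem} with $P(s-\log2)$ in place of $P(s)$. These two matrices differ by $O(\Lambda)$.

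In the stationary case $\Delta\tilde u=-\tilde h$ at time $-r^2$, which bounds the trace.
\end{proof}

\emph{From now on, in the stationary case $P$ denotes the trace-free part of this matrix.} Then \eqref{rem} still holds, and $P'$ is the trace-free part of the right side of \eqref{exact}. In both cases we write
$$m=|P|,\qquad \Theta=P/m.$$
By \eqref{rem}, a point $x_0\in Z$ belongs to $\Sigma$ if and only if $m(s)$ is unbounded.

\section{Non-linear theory}\label{s:non}

\subsection{Estimates for the free boundary term}

The following bound is proved in the Appendix.

\begin{lemma}\label{l:small}
If $|P|=1$, then $\mathbb P(|Q_P|\le\delta)\le C\delta^{1/2}$. If also $\tr P=0$, then $\mathbb P(|Q_P|\le\delta)\le C\delta^{9/10}$. The constant depends only on $n$.
\end{lemma}

Let $\kappa=1/3$ in general, and $\kappa=3/4$ in the stationary case. Write $f_0=f(x_0,0)$.

\begin{lemma}\label{l:force}
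For $x_0\in Z$ and a.e.\ $s\ge2$ with $m(s)\ge1$,
\begin{equation}\label{force}
|P'-f_0V(P)|\le C\big(m^{-\kappa}+e^{-\alpha s}\big).
\end{equation}
The constant depends only on $n$, $\Lambda$ and the H\"older norms of $f,g$.
\end{lemma}

\begin{proof}
Let $W=U_r(\sqrt2\,\xi,-1)$. Up to an error $Cr^\alpha(1+|\xi|)$, the value of $\tilde h$ in \eqref{exact} is $f_0\chi_{\{W>0\}}+g(x_0,0)$. This is true also where $\zeta\ne1$, since there $r|\xi|\ge c$. The constant $g(x_0,0)$ contributes nothing to \eqref{exact}.

We have $q_P(\sqrt2\,\xi,-1)=2Q_P$. By \eqref{rem}, the functions $\chi_{\{W>0\}}$ and $\chi_{\{Q_P>0\}}$ can differ only where $|Q_\Theta|\le C(1+|\xi|^3)/m$. The region $|\xi|>m^{1/50}$ contributes $O(1/m)$. By Lemma~\ref{l:small}, the remaining region contributes at most
$$Cm^{2/50}\big(m^{-47/50}\big)^\gamma,$$
where $\gamma=1/2$ in general and $\gamma=9/10$ in the stationary case. This is $O(m^{-\kappa})$. In the stationary case we finish by taking trace-free parts, recalling that $\tr V(P)=0$.
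\end{proof}

Since $m\le C\Lambda s$, the last term in \eqref{force} is absorbed by the first. Consequently
\begin{equation}\label{m}
m'=f_0N(\Theta)+O(m^{-\kappa}).
\end{equation}
Hence there is $m_*$, independent of $x_0\in Z$, such that $m'\ge c>0$ once $m\ge m_*$. Thus $x_0\in\Sigma$ if and only if $m$ reaches $m_*$. From then on we may use $m$ as the independent variable, and
\begin{equation}\label{red}
\Big|\frac{dP}{dm}-\frac{V(P)}{N(\Theta)}\Big|\le Km^{-\kappa}.
\end{equation}

We record two consequences. First, the ordered eigenvalues are Lipschitz and satisfy
\begin{equation}\label{eig}
\frac{d\lambda_j}{dm}=\frac{v_j}{N(\Theta)}+O(m^{-\kappa})\quad\text{a.e.}
\end{equation}
Indeed, $V(P)$ is scalar on the eigenspaces of $P$. So for small $\eta$ the ordered eigenvalues of $P+\eta V(P)$ are $\lambda_j+\eta v_j$, and Weyl's inequality bounds the effect of the error.

Second, suppose that a group of eigenvalues stays at distance at least $cm$ from the others, and let $\Pi$ be its spectral projection. By the perturbation formula for spectral projections, $|d\Pi/dm|\le Cm^{-1}|[\Pi,dP/dm]|$. Since $V(P)$ commutes with $\Pi$,
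\begin{equation}\label{proj}
\Big|\frac{d\Pi}{dm}\Big|\le Cm^{-1-\kappa}.
\end{equation}

\subsection{Convergence to an equilibrium}

\begin{proof}[Proof of Theorem~\ref{t:par}]
Let $\sigma=\log m$. By \eqref{red},
$$\frac{d\Theta}{d\sigma}=\frac{V(\Theta)}{N(\Theta)}-\Theta+O(e^{-\kappa\sigma}),\qquad
\frac{dN(\Theta)}{d\sigma}=\frac{|V(\Theta)-N(\Theta)\Theta|^2}{N(\Theta)}+O(e^{-\kappa\sigma}).$$
As $N(\Theta)$ is bounded, the function $|V(\Theta)-N(\Theta)\Theta|^2$ is integrable in $\sigma$. It is also uniformly continuous in $\sigma$, so it tends to zero.

By Proposition~\ref{p:eq}, $\Theta$ approaches the union of the finitely many disjoint compact sets $\{A/|A|:A\in\cA_{k,l}\}$. Being continuous, it approaches one of them. Its eigenvalues therefore converge and form at most three separated groups. By \eqref{proj} the corresponding projections converge too. Hence $\Theta\to A/|A|$ for a single $A\in\cA_{k,l}$.

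Now $N(A/|A|)=c_{k,l}|A|$, so \eqref{m} gives $P(s)/s\to c_{k,l}f_0A$. The theorem follows from \eqref{rem}.
\end{proof}

In the stationary case $\tr A=0$, and so $k,l\ge1$.

\subsection{Stability of a family of equilibria}

In this subsection we are in the stationary case. Put $\rho_j=\lambda_j/\lambda_1$.

\begin{prop}\label{p:rate}
After enlarging $m_*$ in terms of $n$ and $K$, the following holds. Let $k,l\ge1$, and suppose that at some $m_0\ge m_*$
\begin{equation}\label{half}
\lambda_k\ge\lambda_1/2,\qquad \lambda_{n-l+1}\le\lambda_n/2.
\end{equation}
Then the type $(k',l')$ satisfies $k'\ge k$ and $l'\ge l$. If the type is $(k,l)$, then for $m\ge m_0$
\begin{equation}\label{dir}
\big|\Theta(m)-A/|A|\big|\le C(m_0/m)^\beta.
\end{equation}
In that case, for $2\le j\le k$ and $\beta_k=2/(k+2)$, we also have
\begin{equation}\label{lower}
m^{\beta_k}\big(1-\rho_j(m)\big)\ge c\,m_0^{\beta_k}\big(1-\rho_j(m_0)\big)-C,
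\end{equation}
and likewise for the negative eigenvalues. The constants $c,C>0$ depend only on $n$ and $K$.
\end{prop}

\begin{proof}
By \eqref{G}, \eqref{b} and \eqref{eig}, whenever $\rho_j>0$,
\begin{equation}\label{logistic}
m\frac{d\rho_j}{dm}=b_j\,\rho_j(1-\rho_j)+e_j,\qquad |e_j|\le K_1m^{-3/4},
\end{equation}
and $b_j\ge b_0$ by Proposition~\ref{p:gap}. Let $K_2=4K_1/b_0$, and take $m_*\ge1$ so large that $K_2m_*^{-3/4}\le\frac14$.

In the range $K_2m^{-3/4}\le\rho_j\le\frac12$ we have $m\,d\rho_j/dm\ge b_0\rho_j/4$. So if $\rho_j\ge K_2m^{-3/4}$ at some $m\ge m_0$, then $\rho_j$ reaches $\frac12$ and never falls below that value again. The same applies to $-P$. In particular \eqref{half} persists, which proves the claim about the type.

Now let the type be $(k,l)$. By what we just proved, the remaining eigenvalues satisfy
$$-K_2m^{-3/4}|\lambda_n|\le\lambda_j\le K_2m^{-3/4}\lambda_1\qquad(k<j\le n-l)$$
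for all $m\ge m_0$. For $j\le k$, equation \eqref{logistic} gives
$$m\frac d{dm}(1-\rho_j)\le-\frac{b_0}2(1-\rho_j)+K_1m^{-3/4}.$$
Hence $1-\rho_j\le C(m_0/m)^\gamma$ with $\gamma=\frac12\min\{b_0,1\}$. The same bound holds for the ratios $\lambda_j/\lambda_n$ with $j>n-l$.

Let $\varepsilon(m)$ be the distance between the ordered spectra of $\Theta$ and $A/|A|$. Since $\tr\Theta=0$ and $|\Theta|=1$,
\begin{equation}\label{eps}
\varepsilon\le C\Big(\max_{j\le k}(1-\rho_j)+\max_{j>n-l}\big(1-\lambda_j/\lambda_n\big)+m^{-3/4}\Big).
\end{equation}
In particular $\int_{m_0}^\infty\varepsilon\,dm/m\le C$.

For $2\le j\le k$, Proposition~\ref{p:gap} gives $b_j\rho_j=\beta_k+O(\varepsilon)$. So $w=m^{\beta_k}(1-\rho_j)$ satisfies
$$\Big|\frac{dw}{dm}\Big|\le C\,\frac\varepsilon m\,w+Cm^{\beta_k-7/4}.$$
Both coefficients are integrable, because $\beta_k<3/4$. Gronwall's inequality yields
$$c\,w(m_0)-C\le w(m)\le Cw(m_0)+C.$$
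The lower bound is \eqref{lower}. The upper bound, its analogue for $-P$, and \eqref{eps} give $\varepsilon\le C(m_0/m)^\beta$.

Finally, the three groups of eigenvalues are $cm$ apart for $m\ge m_0$. By \eqref{proj}, their projections lie within $Cm^{-3/4}$ of their limits. This proves \eqref{dir}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ell}]
By Theorem~\ref{t:par} there is $s_1$ at which the matrix attached to $x_*$ has $m>m_*$ and satisfies \eqref{half} strictly. By continuity in $x_0$, the same is true at $s_1$ for all $x_0\in Z$ near $x_*$. Proposition~\ref{p:rate} gives part (2).

For the nearby points of type $(k,l)$, the estimate \eqref{dir} holds with uniform constants. Since $N$ is Lipschitz and $m$ is comparable to $s$ for $s\ge s_1$, equation \eqref{m} gives
$$m(s)=c_{k,l}f_0|A_{x_0}|\,s+O(s^{1-\beta}).$$
Hence $P(s)=c_{k,l}f_0A_{x_0}s+O(s^{1-\beta})$, and \eqref{rem} proves part (1).

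For part (3) we follow the argument of \cite{Caf}. Let $x,y\in\Sigma_{k,l}$ be close to $x_*$, and put $r=|x-y|$. Apply \eqref{rate} in $B_{2r}(x)$ and in $B_r(y)$. Using first that $\nabla u(y)=0$, and then comparing the two expansions of $\nabla u$ on $B_r(y)$, we find
$$|A_x(y-x)|\le Cr|\log r|^{-\beta},\qquad |A_x-A_y|\le C|\log r|^{-\beta}.$$
These estimates extend to the closure of the set.

The Whitney--Glaeser theorem \cite{Gl} states that a $1$-jet on a closed set, whose Taylor remainders of orders zero and one are $O(r\varpi(r))$ and $O(\varpi(r))$ for a concave modulus $\varpi$, extends to a function of class $C^{1,\varpi}$. We apply it with $\varpi(r)=|\log r|^{-\beta}$ for small $r$. It gives $F\in C^{1,\varpi}(\R^n;\R^n)$ with $F(x)=0$ and $DF(x)=A_x$ at the points of $\Sigma_{k,l}$ near $x_*$. The projection of $F$ on the range of $A_{x_*}$ has rank $k+l$ at $x_*$, so its zero set is the required manifold.

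If $k+l=n$, then \eqref{rate} shows that $\nabla u\ne0$ in a punctured neighborhood of $x_*$.
\end{proof}

\subsection{Existence of singular solutions}

\begin{proof}[Proof of Theorem~\ref{t:ex}]
We may assume $n=k+l$, since a solution can be extended as a constant in the remaining variables.

\emph{Construction.} We use a fixed point argument in the manner of \cite{AW}. Let $A\ne0$ be symmetric, and let $\mathcal G\subset O(n)$ be a group that contains $-I$ and preserves $q_A$. Let $L$ be large, and let $\eta_\delta:\R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\delta,\infty)$.

If $\tr A=0$, Schauder's theorem gives a $\mathcal G$-invariant solution of
$$-\Delta w=\eta_\delta\big(Lq_A+w-w(0)\big)\ \text{ in }B_1,\qquad w=0\ \text{ on }\partial B_1.$$
It is bounded in every $W^{2,q}(B_1)$, uniformly in $L$ and $\delta$. Let $\delta\to0$ along a subsequence, and put $u=Lq_A+w-w(0)$. Then $-\Delta u=1$ in $\{u>0\}$ and $\Delta u=0$ in $\{u<0\}$. Also $\Delta u=0$ a.e.\ in $\{u=0\}$, as for any $W^{2,q}$ function. So $u$ is a solution.

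If $\tr A\ne0$, we argue in the same way on $\R^n\times[-1,0]$ with
$$w(t)=\int_{-1}^te^{(t-\tau)\Delta}\eta_\delta\big(Lq_A+w-w(0,0)\big)\,d\tau,$$
using the Schauder--Tychonoff theorem for locally uniform convergence. In both cases $u$ is even in $x$, so $0\in Z$.

Apply Lemma~\ref{l:split} to $u-Lq_A$. Then add $LA$ to the resulting matrix and $Lq_A$ to the rescaled function. This gives a $\mathcal G$-invariant matrix $P(s)=LA+O(s)$, for which \eqref{rem} and \eqref{force} hold with $\alpha=1$ and with constants independent of $L$. For $s\ge\log L$ we have $e^{-s}\le C/m$, so the constants in \eqref{m} and \eqref{red} are also independent of $L$. If $L$ is large, then $m\ge m_*$ at $s=\log L$, and therefore $0\in\Sigma$.

(1) Take $A\in\cA_{k,l}$ and $\mathcal G=O(k)\times O(l)$. By symmetry $P(s)=a(s)A$. We have $a=L+O(\log L)$ for $s\le\log L$, and $a$ increases afterwards. So $a\ge L/2$ for all $s\ge2$, and the type is $(k,l)$.

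(2) Suppose $k\ge l$, so that $k\ge2$ and $\beta=\beta_k$; the other case is analogous. Take $\mathcal G=\{\pm I\}$ and a trace-free $A$ with $l$ equal negative eigenvalues and $k$ positive ones, such that $\lambda_k=\frac34\lambda_1$. For large $L$, at $s=\log L$ the condition \eqref{half} holds, $1-\rho_k\ge\frac15$, and $m_0$ is comparable to $L$.

Since $k+l=n$, Proposition~\ref{p:rate} shows that the type is $(k,l)$. For $L$ large the right side of \eqref{lower} with $j=k$ is positive. So $\lambda_1-\lambda_k\ge cs^{1-\beta}$ for large $s$. The limit matrix has $k$ equal positive eigenvalues, and hence \eqref{rem} gives the lower bound.

(3) Take the solution from (1). At each $x\in B_1$, with $r=|x|$,
\begin{equation}\label{cone}
|u-aq_A|+r|\nabla u-a\nabla q_A|\le Cr^2,\qquad a\ge L/2.
\end{equation}
For $r\le e^{-2}$ this is \eqref{rem} with $a=a(|\log r|)$. For larger $r$ it follows from the bound on $w$, with $a=L$. In particular $\nabla u\ne0$ away from the origin.

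Let $\varphi\in H^1_0(B_1)$. By the equation,
\begin{align*}
\mathcal E(u+\varphi)-\mathcal E(u)
&=\int|\nabla\varphi|^2-2\int\big((u+\varphi)_+-u_+-\chi_{\{u>0\}}\varphi\big)\\
&\ge\int|\nabla\varphi|^2-2\int\big(|\varphi|-|u|\big)_+.
\end{align*}
Write $|x'|=r\cos\psi$ and $|x''|=r\sin\psi$. Fix a compact interval $J\subset(0,\pi/2)$ that contains the angle of the cone $\{q_A=0\}$ in its interior. By \eqref{cone}, for $L$ large we have $|u|\ge cLr^2$ when $\psi\notin J$. There
$$(|\varphi|-|u|)_+\le\frac{\varphi^2}{4|u|}\le\frac{C\varphi^2}{Lr^2}.$$
On $J$, with the other coordinates fixed, $u$ changes sign and $|\partial_\psi u|\ge cLr^2$. Hence
$$\int_J(|\varphi|-|u|)_+\,d\psi\le\frac{C}{Lr^2}\sup_J\varphi^2\le\frac C{Lr^2}\int_J\big(\varphi^2+\varphi_\psi^2\big)\,d\psi.$$
The angular density $\cos^{k-1}\psi\,\sin^{l-1}\psi$ is comparable to one on $J$. Integrating, and using Hardy's inequality in dimension $k+l\ge3$, we get
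$$\int(|\varphi|-|u|)_+\le\frac CL\int\Big(\frac{\varphi^2}{r^2}+|\nabla\varphi|^2\Big)\le\frac CL\int|\nabla\varphi|^2.$$
For $L$ large, it follows that $\mathcal E(u+\varphi)-\mathcal E(u)\ge\frac12\int|\nabla\varphi|^2$. If $n>k+l$, apply this inequality on each slice and integrate in the remaining variables.
\end{proof}

\subsection{Some final remarks}

\noindent\emph{Remark.} For $n=3$ the stationary types are $(1,1)$, $(2,1)$ and $(1,2)$, which is the list of \cite{ASW2}. When $k+l=n$, estimate \eqref{rate} shows that the zero set meets each small sphere about the singular point in a hypersurface that, after rescaling, is $C^1$-close to a product $\mathbb S^{k-1}\times\mathbb S^{l-1}$.

\medskip
\noindent\emph{Remark.} Our results concern the set $\Sigma$. They do not describe the points of $Z\setminus\Sigma$, where $u$ grows at most quadratically; these include the degenerate points of \cite{AW}. We also claim no rate of convergence for solutions that depend on time.

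\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{l:small}]
Some eigenvalue satisfies $|\lambda_j|\ge n^{-1/2}$. Condition on the other coordinates of $\xi$. The density of $\xi_j^2$ is at most $C\tau^{-1/2}$, so an interval of length $C\delta$ has probability at most $C\delta^{1/2}$.

If $\tr P=0$, then $\lambda_1\ge c$ and $\lambda_n\le-c$. Therefore
$$\big|\E\,e^{iyQ_P/2}\big|=\prod_j(1+\lambda_j^2y^2)^{-1/4}\le\frac C{1+|y|},$$
which is bounded in $L^{10/9}(\R)$. By the Hausdorff--Young inequality, $Q_P$ has a density bounded in $L^{10}(\R)$. H\"older's inequality completes the proof.
\end{proof}

\end{document}
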